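\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notations}
\newtheorem{chal}[thm]{Challenge}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\adm}{\mathrm{adm}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\SZ}{{\mathcal{SZ}}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\W}{{\mathbb W}}
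\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[Additive Chow groups]{Additive Chow groups in all degrees,\\ over fields and over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bloch and Esnault defined groups $SH^p(X,n)$ using cycles on the degenerate simplices $\sum t_i=0$, and computed the groups of $0$-cycles of a field. Let $X=\Spec A$ be smooth over a field or over a Dedekind domain of mixed characteristic. For all $p$ and $n$, and with integral coefficients, we identify $SH^p(X,n)$ with the relative motivic cohomology of the dual numbers over $A$ with generator in degree one. In characteristic $0$ this gives $\Omega_A^{2p-n-1}$ for $n\ge p$. In positive characteristic it gives the big de Rham--Witt forms $\W_{n-p+1}\Omega_A^{2p-n-1}$. For $A=\Z$ the groups are $\Z$ if $n=2p-1$, finite of order $((p-1)!)^2$ if $n=2p-2$, and zero otherwise.
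\end{abstract}
\subjclass{Primary 14C15, 14C35}
\maketitle

\section{Introduction}

Let $k$ be a field or a Dedekind domain of mixed characteristic, let $A$ be a smooth $k$-algebra, and put $X=\Spec A$. Our aim is to compute the homology $SH^p(X,n)$ of the complex $\SZ^p(X,\bullet)$ of codimension $p$ cycles on
$$X\times Q^\bullet,\qquad Q^n=\Spec\Big(\Z[t_0,\dotsc,t_n]/(\textstyle\sum t_i)\Big),$$
which meet the faces properly and avoid $X\times\{0\}$. These groups were introduced by Bloch and Esnault \cite{BE1}, who proved that $SH^n(k,n)\cong\Omega_k^{n-1}$ for a field $k$. All differential forms in this note are absolute.

Divisors already suggest the general answer. Write $I=(t_0,\dotsc,t_n)$. The simplicial ring
$$A[\ve]:=\sO(X\times Q^\bullet)$$
has $\pi_0=\pi_1=A$ and no other homotopy, and its ideal $I^2$ is acyclic. It is a ring of dual numbers whose generator has degree $1$. A divisor avoiding $X\times\{0\}$ has a unique equation which is a quotient of two elements of $1+I$. Reducing this equation modulo $I^2$ identifies $SH^1(X,*)$ with the homotopy of the relative units of $A[\ve]$.

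In higher codimension we replace the units by the motivic complex $\Z(p)$ of Elmanto--Morrow \cite{EM} and Bouis \cite{Bo1}, which detects nilpotents. For an ideal $J\subset R$, let $\Z(p)(R,J)$ be the fibre of $\Z(p)(R)\to\Z(p)(R/J)$. Applying this in each simplicial degree and taking the total complex, put
\begin{equation}\label{defM}
M^p(A):=\big|\Z(p)(A[\ve]/I^2,\,I/I^2)\big|.
\end{equation}

\begin{thm}\label{main}
For $p\ge1$ one has $\SZ^p(X,\bullet)\simeq M^p(A)[2p-1]$. Thus
$$SH^p(X,n)\cong H^{2p-n-1}(M^p(A))$$
for all $n$, and there is a convergent spectral sequence
$$SH^p(X,n)\Longrightarrow K_{n+1}(A[\ve],I).$$
\end{thm}

Over a field the right hand side can be written down completely.

\begin{thm}\label{field}
Let $k$ be a field and $p\ge1$. Then $SH^p(X,n)=0$ unless $p\le n\le 2p-1$. In this range
$$SH^p(X,n)\cong\begin{cases}\Omega_A^{2p-n-1}&\text{if }\operatorname{char}k=0,\\[2pt]
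\W_{n-p+1}\Omega_A^{2p-n-1}&\text{if }\operatorname{char}k>0,\end{cases}$$
where $\W_m\Omega^\bullet$ is the big de Rham--Witt complex of length $m$.
\end{thm}

Since $\W_1\Omega^\bullet=\Omega^\bullet$, the case $A=k$, $n=p$ gives back the groups found in \cite{BE1}. The characteristic shows up one step later: $SH^2(\Q,3)\cong\Q$, whereas $SH^2(\F_2,3)\cong\Z/4$. The vanishing for $n\ge2p$ is the additive analogue of the Beilinson--Soul\'e conjecture.

For an arithmetic example, take cycles on $Q^\bullet$ itself.

\begin{thm}\label{integers}
For $p\ge1$ one has $SH^p(\Z,2p-1)\cong\Z$, and $SH^p(\Z,2p-2)$ is finite of order $((p-1)!)^2$. All other groups $SH^p(\Z,n)$ vanish.
\end{thm}

The affineness of $X$ cannot be dropped. The sheaf $M^1$ is $\sO_X$, and an elliptic curve has $H^1(X,\sO_X)\neq0$ but $SH^1(X,0)=0$.

Work after \cite{BE1} has mostly concerned a different, cubical complex with a modulus condition \cite{BE2}. Its groups in the Milnor range were computed by R\"ulling for fields \cite{Ru}, and by Krishna--Park \cite{KP2} and Gupta--Krishna \cite{GK} for regular semi-local rings. Park constructed regulators on its $1$-cycles \cite{Pa}. On the side of $K$-theory, Land and Tamme \cite{LT} relate $A[\ve]$ to the coordinate axes $A[x,y]/(xy)$. The $K$-groups of the axes were computed by Hesselholt in positive characteristic \cite{He}, and by Angeltveit and Gerhardt over $\Z$ \cite{AG}. Theorem \ref{field} realizes the groups in Hesselholt's formula by cycles. The order in Theorem \ref{integers} is deduced from \cite{AG}.

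The proof of Theorem \ref{main} has two geometric steps. The usual moving lemmas do not keep a cycle away from the origin. In Section \ref{s3} we move instead cycles on a product with $\A^p$, in the spirit of the Friedlander--Suslin complex \cite{FS}, and convert them into cycles on $X\times Q^\bullet$. This expresses $SH^p$ through the Zariski localizations of the $X\times Q^n$ along the origin. In Section \ref{s4} we replace these by henselizations, using traces and semi-local simplices as in \cite{Su}, \cite{Le2}. Section \ref{s5} computes $M^p(A)$ one weight at a time, a method familiar from topological cyclic homology \cite{He}, \cite{Spe}.

\section{The additive Chow groups}

From now on $p\ge1$, and $A$ may also be a localization of a smooth $k$-algebra.

\begin{nota}\label{nota}
For $\delta\in\{0,1\}$ and a finite nonempty set $S$, put
$$\Delta_\delta^S=\Spec\Big(\Z[t_i:i\in S]/(\textstyle\sum t_i-\delta)\Big).$$
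For $S=[n]=\{0,\dotsc,n\}$ we get $Q^n=\Delta_0^n$ and the usual simplex $\Delta^n=\Delta_1^n$. The faces of $\Delta_\delta^S$ are the $\Delta_\delta^{S'}$ with $S'\subset S$, and the vertices are those with $\#S'=1$. Every vertex of $Q^n$ is the origin. We write $\partial_j$ for the face $t_j=0$, and $\pi_j$ for the degeneracy which adds $t_j$ and $t_{j+1}$.

Let $Y$ be affine. A closed subset of $Y\times\Delta_\delta^n$ is \emph{admissible} if it misses $Y\times v$ for every vertex $v$. It is then contained in a hypersurface $\mu=1$, where $\mu=\sum a_it_i$ vanishes on each $Y\times v$.

For a simplicial object $G_\bullet$ in complexes, $|G_\bullet|$ is the total complex. Put $G_S=G_{\#S-1}$, shifted by $\#S-1$. With the alternating face differential, the natural map
\begin{equation}\label{skel}
\bigoplus_{S\subset\N\text{ finite},\ S\ne\emptyset}G_S\longrightarrow|G_\bullet|
\end{equation}
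is an equivalence; the part with $S\subset[N]$ computes the $N$-skeleton. An element of a simplicial abelian group is a \emph{normalized cycle} if all its faces vanish. Every homology class contains one.

For a function $b=\sum b_it_i$ on $X\times Q^n$, set
$$b^{(j)}=\sum_{i\ge j}b_it_i,\qquad \tilde b^{(j)}=\sum_{i>j}\pi_j^*(b_{i-1})\,t_i,$$
the latter on $X\times Q^{n+1}$. Then
\begin{equation}\label{prism}
b^{(0)}=b,\quad b^{(n+1)}=0,\quad\partial_j^*\tilde b^{(j)}=b^{(j)},\quad\partial_{j+1}^*\tilde b^{(j)}=b^{(j+1)}.
\end{equation}
For $i\ne j,j+1$, the map $\pi_j\partial_i$ factors through a proper face of $Q^n$.
\end{nota}

The ring $A[\ve]$ is the symmetric algebra of a simplicial free module equivalent to $A[1]$. Its part of weight $w$, that is, of degree $w$ in the $t_i$, is therefore $(\bigwedge^w_AA)[w]$ \cite[I.4.3.2]{Il}. This proves the assertions about $A[\ve]$ and $I^2$ made in the introduction.

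\begin{defn}
Let $\sZ_\delta(X,n)$ be the free abelian group on the admissible integral closed subschemes of $X\times\Delta^n_\delta$ of codimension $p$ which meet all faces properly. Following \cite{BE1}, put $\SZ^p(X,\bullet)=\sZ_0(X,\bullet)$ and $SH^p(X,n)=H_n(\SZ^p(X,\bullet))$.
\end{defn}

For $f\in A$, let $f\star$ be the pull-back of cycles along $t\mapsto ft$. On $0$-cycles over a field this action is additive in $f$ \cite{BE1}. In general it gives a module over the big Witt vectors, as in \cite{We}, \cite{KP1}.

\begin{lem}\label{witt}
$SH^p(X,n)$ is a $\W(A)$-module on which $[f]$ acts by $f\star$. Each element is killed by the kernel of $\W(A)\to\W_e(A)$ for some $e$.
\end{lem}

\begin{proof}
For $Z\in\SZ^p(X,n)$, let $\tilde Z$ be its pull-back to $X\times Q^n\times\A^1$ along $(t,x)\mapsto xt$. It misses $t=0$ and $x=0$, and in the coordinates $(xt,x)$ it is $Z\times\G_m$. For a monic $g\in A[x]$, let $g\star Z$ be the push-forward of $\tilde Z\cdot\operatorname{div}(g)$ to $X\times Q^n$. Since $g$ is monic, the intersection is proper on every face and the projection is finite. So $g\star$ is an endomorphism of $\SZ^p(X,\bullet)$.

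Over a generic point of $Z$, the intersection is the $0$-cycle of nonzero roots of $g$. Hence taking the union of roots adds the operators, and taking pairwise products of roots composes them. These are the ring operations on the Witt vectors $T^{\deg g}g(1/T)\in1+TA[[T]]$. Every truncated Witt vector is of this form, so it remains to prove continuity.

Let $Z$ be a normalized cycle supported in $\mu=1$, where $\mu$ has degree $e$ in $t$. Let $g,g'$ be monic of degree $d$ with $\deg(g'-g)<d-e$. The polynomial
$$G_j=g(x)+\tilde\mu^{(j)}(xt)\,\big(g'(x)-g(x)\big)$$
is monic in $x$, whether we keep $t$ or $xt$ fixed. The construction above therefore defines $G_j\star\pi_j^*Z\in\SZ^p(X,n+1)$. By \eqref{prism}, and because $\mu=1$ on $Z$, the boundary of $\sum(-1)^jG_j\star\pi_j^*Z$ is $g'\star Z-g\star Z$.
\end{proof}

\begin{prop}\label{MV}
If $f,f'$ generate the unit ideal of $A$, then
$$\SZ^p(X,\bullet)\to\SZ^p(X_f,\bullet)\oplus\SZ^p(X_{f'},\bullet)\to\SZ^p(X_{ff'},\bullet)$$
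is a distinguished triangle.
\end{prop}

\begin{proof}
The operator $f\star$ kills cycles lying over $f=0$, and is bijective on $\SZ^p(X_f,\bullet)$. Let $Z$ be a cycle over $X_f$, supported in $\mu=1$. For large $N$, the coefficients of $\mu(f^Nt)$ come from $fA$. Then $f^N\star Z$ is closed in $X\times Q^n$ and belongs to $\SZ^p(X,n)$. Thus $\SZ^p(X_f,\bullet)$ is obtained from $\SZ^p(X,\bullet)$ by inverting $f\star$.

The elements $[f],[f']$ generate the unit ideal of each $\W_e(A)$, since they act by $f^i,f'^i$ on its graded pieces. By Lemma \ref{witt}, our sequence induces a short exact sequence on each homology group.
\end{proof}

\section{Additive Chow groups and motivic cohomology}\label{s3}

Let $E(Y)$ be the $\A^1$-invariant motivic complex of weight $p$ of a scheme $Y$, represented by Spitzweck's spectrum \cite{Sp}, and shifted by $[2p]$. Let $E_W(Y)$ be the version with supports in $W$. Write $E_\adm(Y\times\Delta^n_\delta)$ for the colimit over admissible supports, and $z^p(Y,\bullet)$ for Bloch's cycle complex. We use the following known facts.

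\begin{itemize}
\item[(a)] $E$ satisfies Zariski descent, is insensitive to nilpotents, and commutes with filtered colimits of rings. A finite flat local complete intersection morphism has a trace, which is a map of sheaves. Traces are compatible with base change and disjoint unions, and trace after pull-back is multiplication by the degree \cite{DJK}.

\item[(b)] If $Y$ is smooth over $k$ and $W$ has codimension $\ge p$, then $E_W(Y)$ is the group of codimension $p$ cycles supported on $W$, placed in degree $0$. This is compatible with pull-backs which preserve the codimension \cite{Le1}, \cite{Sp}.

\item[(c)] Let $k$ be a field or a discrete valuation ring. For $Y$ smooth and $W\subset Y$ closed, the resulting map
$$z^p_W(Y,\bullet)\to|E_{W\times\Delta^\bullet}(Y\times\Delta^\bullet)|\simeq E_W(Y)$$
is an equivalence. For fields see \cite{Le2}. The other case follows from the localization sequences of \cite{Le1}, \cite{Sp}.

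\item[(d)] Suppose moreover that the residue field of $k$ is infinite. Let $U$ be open in a smooth scheme $Y$. Call a cycle in $z^p(U,\bullet)$ \emph{extendable} if its closure lies in $z^p(Y,\bullet)$. On any finitely generated subcomplex of $\bigoplus_{T\subset[N]}z^p(U,T)$, the map \eqref{skel} is homotopic to a map with extendable values, by a homotopy which preserves extendability. This map and the homotopy are linear combinations of pull-backs along maps $\mathrm{id}_U\times f$, where $f$ is a morphism between simplices (\cite{Bl}, \cite[Theorem 1.9]{Le1}; see also \cite[\S3.2]{Le2}).
\end{itemize}

By (b) there is a cycle class map
$$c:\sZ_\delta(X,\bullet)\longrightarrow|E_\adm(X\times\Delta_\delta^\bullet)|.$$

\begin{prop}\label{move}
If $k$ is a field or a discrete valuation ring, then $c$ is an equivalence for $\delta=0$ and for $\delta=1$.
\end{prop}

By a limit argument we may take $A$ smooth. We may also assume that the residue field of $k$ is infinite. Indeed, if it is finite, take for each prime $q$ an infinite tower of finite \'etale local extensions of $k$ of $q$-power degree. Traces act on both sides of $c$. So the result over the union of the tower shows that the homology of the cone of $c$ is $q$-primary torsion, for every $q$.

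We use general position in the following form. Let $Y\times\A^r\to Y'$ be a smooth morphism of smooth $k$-schemes, and let $\Gamma\subset Y'$ have codimension $\ge p$. Then for general $\xi\in k^r$ the preimage of $\Gamma$ in $Y\times\{\xi\}$ has codimension $\ge p$. Here ``general'' means that $\xi$ avoids a proper closed subset in each fibre of $\A^r_k$.

We first need a model for $E_W$ which can be restricted to faces. Let $F=X\times\Delta^n_\delta$, and let $W\subset F$ be closed. Write $v$ and $y$ for the coordinates on $\A^p$ and $\Delta^m$. Let $B_W(F,m)$ be the free abelian group on the integral closed subschemes
$$\Gamma\subset F\times\A^p\times\Delta^m$$
of codimension $p$ such that
\begin{itemize}
\item[(i)] $\Gamma\cap\{v=0\}\subset W\times\Delta^m$;
\item[(ii)] $\Gamma$ meets $F'\times\A^p\times G$ properly for all faces $F'$ of $F$ and $G$ of $\Delta^m$.
\end{itemize}
The intersection with $v=0$ need not be proper. Restricting the cohomology class of $\Gamma$ to $v=0$ nevertheless defines
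$$\kappa:B_W(F,\bullet)\to|E_{W\times\Delta^\bullet}(F\times\Delta^\bullet)|\simeq E_W(F).$$

\begin{lem}\label{virtual}
$\kappa$ is an equivalence.
\end{lem}

\begin{proof}
Put $s_j=\sum_{i>j}y_i$ on $\Delta^{m+1}$. Given a family of maps with a parameter $s$, substituting $s=s_j$ and composing with $\pi_j$ gives the usual homotopy between the pull-backs at $s=0$ and $s=1$, provided the cycles involved are in good position.

Define $\tilde B\supset B_W(F,\bullet)$ by asking (ii) only for $F'=F$. The map $\kappa$ is defined on $\tilde B$. By (c) and homotopy invariance, it is an equivalence on the subcomplex $z^p_{W\times\A^p}(F\times\A^p,\bullet)$. Let $K$ be the complex of cycles in $z^p((F\setminus W)\times\A^p,\bullet)$ which miss $v=0$. The quotient of $\tilde B$ by our subcomplex consists of the extendable cycles in $K$. The operations in (d) preserve disjointness from $v=0$, so this quotient is quasi-isomorphic to $K$.

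Now $K$ is contracted by the family $v\mapsto sv$. The cycles of this homotopy are in good position: they are empty where $s_j=0$, and elsewhere they differ from a pull-back along $\pi_j$ by a rescaling of $v$. Hence $\kappa$ is an equivalence on $\tilde B$.

To compare $\tilde B$ with $B_W(F,\bullet)$, use the automorphisms
$$(t,v)\mapsto(t+sLv,v),$$
where $L$ is a linear map from $\A^p$ to the space of translations of $\Delta_\delta^n$. They fix the locus $v=0$ pointwise, so they define a homotopy on $\tilde B$. Fix finitely many generators $\Gamma$ and take $L$ general. On a face $F'\times\A^p\times G$, the pulled back cycle has codimension $\ge p$ in the locus $v\ne0$, $s\ne0$, by general position. The locus $v=0$ itself has codimension $p$. On the locus $s=0$ the cycle agrees with the unmoved one. Thus the cycles obtained at $s=1$ satisfy (ii), and the homotopy preserves (ii). So $\tilde B/B_W(F,\bullet)$ is acyclic.
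\end{proof}

\begin{proof}[Proof of Proposition \ref{move}]
For finite nonempty $S,T\subset\N$, let $B(S,T)$ be the union over admissible $W$ of the groups $B_W(X\times\Delta^S_\delta,\#T-1)$. Lemma \ref{virtual} and \eqref{skel} give an equivalence
$$\kappa:B=\bigoplus_{S,T}B(S,T)\longrightarrow|E_\adm(X\times\Delta^\bullet_\delta)|.$$
Define $\iota:\bigoplus_S\sZ_\delta(X,S)\to B$ by $\iota Z=Z\times\A^p\in B(S,\{0\})$. Then $\kappa\iota=c$. On each finitely generated subcomplex $B_0\subset B$ we construct a chain map $\Theta:B_0\to\sZ_\delta(X,\bullet)$ with
\begin{equation}\label{two}
\Theta\iota Z=Z\ \text{ whenever }\iota Z\in B_0,\qquad c\,\Theta\simeq\kappa.
\end{equation}
The first property shows that $c$ is injective on homology, and the second that it is surjective.

Enlarging $B_0$, we may suppose that it is spanned by finitely many integral cycles, among which are all components of their faces. Choose $n,m$ such that only sets $S\subset[n]$ and $T\subset[m]$ occur. Choose $\mu=\sum a_it_i$ on $X\times\Delta^n_\delta$, vanishing at the vertices and equal to $1$ on all the sets $W$ which occur. By (i), on each generator of $B_0$ there is an equation
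\begin{equation}\label{null}
(1-\mu)^r=\sum_{l=1}^pb_l(t,v,y)\,v_l,\qquad r\ge1.
\end{equation}
Let $N$ exceed the degrees in $y$ of all these polynomials $b_l$.

Put $V=[n]\times[m]$. For $\tau\subset V$ nonempty, let $\tau_1,\tau_2$ be its projections, and let $t_\tau=\prod_{(i,j)\in\tau}t_{ij}$. Choose $\xi_\tau\in k^p$, and a vector $\eta_\tau$ parallel to the face $\Delta^{\tau_2}$ of $\Delta^m$. Let $e_j$ be the vertices of $\Delta^m$. Define
$$\theta:(X\times\Delta^V_\delta)\setminus\{\mu=0\}\longrightarrow X\times\Delta^n_\delta\times\A^p\times\Delta^m$$
over $X$ by
\begin{equation}\label{theta}
t_i=\sum_jt_{ij},\quad v=\mu^N\sum_\tau t_\tau\xi_\tau,\quad
y=\frac1\mu\sum_{i,j}a_it_{ij}e_j+\sum_\tau t_\tau\eta_\tau .
\end{equation}
Here $\mu$ and $a_i$ are pulled back by the first formula. The map $\theta$ sends the face indexed by $\sigma\subset V$ into $X\times\Delta_\delta^{\sigma_1}\times\A^p\times\Delta^{\sigma_2}$. Let $\Gamma\in B_0(\sigma_1,\sigma_2)$ be a generator. We claim that $\theta^*\Gamma\in\sZ_\delta(X,\sigma)$ for general parameters.

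First, by the choice of $N$, equation \eqref{null} pulls back to $(1-\mu)^r=\mu h$ with $h$ a polynomial. This defines a closed subset of $X\times\Delta^\sigma_\delta$ disjoint from $\mu=0$. So $\theta^{-1}\Gamma$ is closed in $X\times\Delta_\delta^\sigma$ and admissible, for every value of the parameters.

Next, consider the open subset $\mu t_\sigma\ne0$ of this face. There the parameters $\xi_\sigma,\eta_\sigma$ translate $v$ and $y$ freely, and $\Delta^\sigma_\delta\to\Delta_\delta^{\sigma_1}$ is smooth. For general parameters, $\theta^{-1}\Gamma$ therefore has codimension $\ge p$ in this open subset. By (ii) the same holds for every $\sigma'\subset\sigma$. These open subsets of faces cover $\theta^{-1}\Gamma$, so the claim follows.

The totally ordered subsets $\sigma\subset V$ are the simplices of the standard triangulation of a product of two simplices. Subdivision, that is, the shuffle map, is an equivalence
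\begin{equation}\label{subdiv}
B_0\longrightarrow\bigoplus_\sigma B_0(\sigma_1,\sigma_2),
\end{equation}
where the summand $\sigma$ has degree $\#\sigma-1$. Both sides are homotopy colimits over posets of cells. Let $\Theta$ be \eqref{subdiv} followed by $\theta^*$. On the face $S\times\{0\}$ we have $t_i=t_{i0}$ and $y=e_0$, and $\mu=1$ on $Z$. So $\Theta\iota Z=Z$.

For the second property in \eqref{two} we work with cohomology classes, which can be pulled back without general position. Let $\theta_0$ be $\theta$ with all parameters zero. On $X\times\Delta_\delta^{V\times[1]}$, use \eqref{theta} with $t_{ij}=t_{ij0}+t_{ij1}$, but with $t_\tau$ replaced by $\prod_\tau t_{ij1}$. This map restricts to $\theta_0$ on $V\times\{0\}$ and to $\theta$ on $V\times\{1\}$. Preimages of supports are still closed and admissible, by the same argument. Triangulating the prism, we get a homotopy from $c\,\Theta$ to the map defined by $\theta_0^*$.

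Finally, $\theta_0$ lands in $v=0$. So with $W=\{\mu=1\}$, the map $\theta_0^*$ factors through
$$E_{W\times\Delta^{\sigma_2}}(X\times\Delta_\delta^{\sigma_1}\times\Delta^{\sigma_2})\xleftarrow{\ \sim\ }E_W(X\times\Delta_\delta^{\sigma_1}).$$
On the right hand side it is the simplicial operator attached to $\sigma\to\sigma_1$. These surjections are natural in $\sigma$. Hence the induced map to $|E_\adm(X\times\Delta_\delta^\bullet)|$ is homotopic to the one which leaves a class on $\Delta_\delta^{\sigma_1}$ where it is. The latter map is $\kappa$.
\end{proof}

Put $R_n=(1+I)^{-1}\sO(X\times Q^n)$, so that $\Spec R_n$ is the complement of all admissible subsets. Since $E(X\times Q^n)\simeq E(X)$, we have
\begin{equation}\label{zar}
|E_\adm(X\times Q^\bullet)|\simeq|E(R_\bullet,I)|[-1],
\end{equation}
where $E(R_n,I)$ is the fibre of $E(R_n)\to E(A)$.

\section{Passage to the henselization}\label{s4}

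In this section $A$ is local, so the $R_n$ are local. Let $R_n^h$ be the henselization of $R_n$ along $I$.

\begin{prop}\label{hensel}
The map $|E(R_\bullet)|\to|E(R_\bullet^h)|$ is an equivalence.
\end{prop}

This is not a formal property of homotopy invariant theories. The points of an abelian variety over a field $A$ are constant on $R_\bullet$, while on $R^h_\bullet$ their $\pi_1$ is the Lie algebra. What distinguishes $E$ is the next lemma. Its proof is a variant of Voevodsky's injectivity argument for presheaves with transfers \cite{Vo}.

For $Y$ affine, let $D(Y)$ be the cone of $|E_\adm(Y\times\Delta^\bullet)|\to E(Y)$. It inherits traces, insensitivity to nilpotents and continuity from $E$. For $Y$ semi-local, $D(Y)=|E(\hat\Delta^\bullet_Y)|$, where $\hat\Delta^m_Y$ is the semi-localization of $Y\times\Delta^m$ at the vertices of the closed fibres.

\begin{lem}\label{eff}
If $P$ is a local ring of a smooth $k$-scheme, then $D(P)=0$.
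\end{lem}

\begin{proof}
For $p=1$, $D(P)$ is a shift of the simplicial group of units of $\hat\Delta_P^\bullet$. This is contracted by $u\mapsto1+s_j(\pi_j^*u-1)$. Assume $p\ge2$. We may suppose that $k$ is local and dominated by $P$. By the trace argument of Section \ref{s3}, we may suppose that the residue field of $P$ is infinite.

If $\dim P\le1$, every cycle in $z^p(P,\bullet)$ misses the vertices. The lemma then follows from (c) and Proposition \ref{move} with $\delta=1$.

In general, a homology class $\alpha$ of $D(P)$ comes from an affine $Y$ which has $P$ as a local ring, has irreducible closed fibre over $k$, and has an \'etale map $\rho:Y\to\A^d_k$. By the case just treated, $\alpha$ vanishes on an affine open $U$ containing the generic point of that fibre. For $\xi\in P^d$, let $C$ be the pull-back of $Y$ along
$$\A^1_P\to\A^d_k,\qquad\lambda\mapsto\rho|_P+\lambda\xi.$$
This is a smooth affine curve over $P$, with a map to $Y$ and a diagonal section $\Sigma$ over $\lambda=0$. For general $\xi$, only finitely many points of the closed fibre of $C$ map outside $U$.

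Let $\bar C$ be a projective closure of $C$ over $P$. Since $\Sigma$ is affine, the maps $H^1(\bar C,\sO((r-1)\Sigma))\to H^1(\bar C,\sO(r\Sigma))$ are surjective. They are maps of noetherian modules, so they are bijective for all large $r$. For such $r$, some section of $\sO(r\Sigma)$ generates it along $\Sigma$. We obtain $f:\bar C\to\P^1_P$ with $f^{-1}(\infty)=r\Sigma$. Over a neighbourhood of $\infty$, the map $f$ is finite with source contained in $C$. It is then a flat local complete intersection of degree $r$.

In this neighbourhood choose a $P$-point, disjoint from $\infty$, whose fibre maps into $U$. Take a coordinate $z$ on $\P^1_P$ with value $0$ at $\infty$ and $1$ at this point. Let $L$ be the semi-localization along $z=0,1$. The trace along $f$ of the pull-back of $\alpha$ is a class in $D(L)$. It restricts to $r\alpha$ at $z=0$ and to $0$ at $z=1$.

These two restrictions agree. Indeed $s_j$ takes the value $0$ or $1$ at each vertex, so $z=s_j$ defines a cosimplicial homotopy between the two maps $\hat\Delta_P^\bullet\to\hat\Delta_L^\bullet$. Thus $r\alpha=0$ for all large $r$, and $\alpha=0$.
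\end{proof}

Fix $m$ and $i$, and put $\sH(P)=H^iE_\adm(\Spec P\times\Delta^m)$ for a ring $P$. Identify $\Delta^m$ with $\A^m$ so that one vertex is $y=0$. Let $P$ be semi-local, and let $s\in P$ have value $0$ or $1$ at each closed point. Then pull-back along $y\mapsto sy$ preserves admissibility, and defines an operator $s\star$ on $\sH(P)$. One has $1\star=\mathrm{id}$ and $0\star=0$.

\begin{lem}\label{htp}
Let $P_\bullet$ be $R_\bullet$ or $R_\bullet^h$. Let $P_n\{z\}$ be the localization of $P_n[z_1,\dotsc,z_r]$ at the closed point of $z=0$. Suppose that $\gamma\in\sH(P_n\{z\})$ vanishes on each face $t_i=0$. Then for $b\in(IP_n)^{\oplus r}$, the specializations $\gamma(b)$ and $\gamma(0)$ are homologous in $\sH(P_\bullet)$.
\end{lem}

\begin{proof}
Let $h_j\in\sH(P_{n+1})$ be the image of $\gamma$ under the local homomorphism which is $\pi_j^*$ on $P_n$ and sends $z$ to $\tilde b^{(j)}$. By \eqref{prism}, the boundary of $\sum(-1)^jh_j$ is $\gamma(b)-\gamma(0)$.
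\end{proof}

\begin{proof}[Proof of Proposition \ref{hensel}]
Lemma \ref{eff} applies to $R_n$ and, by continuity, to $R_n^h$. So it suffices to show, for each $m$ and $i$, that $\sH(R_\bullet)\to\sH(R_\bullet^h)$ is a quasi-isomorphism.

We first explain how to descend a class $\gamma\in\sH(P^h)$, where $P=R_n$. The ring $P^h$ is a filtered colimit of localizations, at the closed point $x=1$, of algebras
$$\bar P=P[x]/(g),\qquad g\text{ monic},\quad g\equiv x^{d-1}(x-1)\bmod I.$$
(By Zariski's main theorem, an \'etale neighbourhood is a localization of a finite algebra with reduction $A\times A'$. Take for $x$ a lift of $(1,0)$; cf.\ \cite[Ch.\ XI]{Ra}.) So $\gamma$ is defined over some $\bar P[1/u]$, with support in $\phi(y)=1$, where $\phi$ vanishes at the vertices. We may arrange that any given relations among the faces of $\gamma$ already hold there. Multiplying $u$ by $x^d$ and by a unit of $A$, we may also arrange $u\equiv x^d\bmod I\bar P$. Modulo $I$, the element $x^d$ is the idempotent of the component $x=1$.

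Since $\phi(0)=0$, for large $N$ the coefficients of $\phi(u^Ny)$ come from $u\bar P$. If $s$ is a multiple of $u^N$, the pull-back of $\gamma$ along $y\mapsto sy$ thus has support closed in $\Spec\bar P\times\Delta^m$ and disjoint from $u=0$. We extend it by zero, and still call it $s\star\gamma$. For $s=u^{N+1}$ its support is admissible, and we put
$$\beta=\Tr_{\bar P/P}(s\star\gamma)\in\sH(P).$$
This construction commutes with restriction to the faces.

\emph{Surjectivity.} Let $\gamma$ be a normalized cycle. Then so is $\beta$. Write $\bar P\otimes_PP^h=P^h\times P'$. The image of $\beta$ in $\sH(P^h)$ is a sum of two terms. The first is $s\star\gamma$ with $s\in1+IP^h$. It is homologous to $\gamma$, by Lemma \ref{htp} applied to $(1+z)\star\gamma$. In $P'$ we can write $u=\sum u_lx^l$ with $u_l\in IP^h$. The second term is the value at $z_l=u_l$ of
$$\Tr_{P'/P^h}\Big(\big(u^N\textstyle\sum z_lx^l\big)\star\gamma\Big).$$
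This family vanishes on the faces and at $z=0$. So the second term is a boundary, and $\beta$ maps to the class of $\gamma$.

\emph{Injectivity.} Let $\alpha\in\sH(R_{n-1})$ be a normalized cycle which becomes $\partial_0\gamma$, where $\gamma\in\sH(R_n^h)$ has all other faces zero. Then the boundary of $\beta$ is $\Tr(s\star\alpha)$, with $g$ and $s$ restricted to $t_0=0$. The pair $(g,s)$ is obtained from
$$\Big(x^{d-1}(x-1)+\sum_{l<d}z_lx^l,\ \ x^d+\sum_{l<d}z'_lx^l\Big)$$
by giving $z,z'$ values in $I$. Since $\alpha$ is defined over $R_{n-1}$, the class $\Tr(s\star\alpha)$ is defined in this whole family. At $z=z'=0$ the algebra is $R_{n-1}\times R_{n-1}[x]/(x^{d-1})$ and $s=(1,0)$, so the trace is $\alpha$. By Lemma \ref{htp}, $\alpha$ is a boundary in $\sH(R_\bullet)$.
\end{proof}

\section{Differential forms}\label{s5}

We now compute the complex \eqref{defM}. Let $J\subset R$ be a nilpotent ideal. By \cite{EM} and \cite{Bo1},
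\begin{equation}\label{rel}
\Z(p)(R,J)_\Q\simeq L\Omega^{<p}_{(R,J)}\otimes\Q[-1],\qquad
\Z(p)(R,J)^\wedge_\ell\simeq\Z_\ell(p)(R,J)
\end{equation}
for every prime $\ell$. Here $L\Omega$ is the derived de Rham complex, and $\Z_\ell(p)$ is the syntomic complex of the $\ell$-adic completion. Both commute with geometric realizations, the second after $\ell$-adic completion \cite[\S5]{AMMN}. So they compute $M^p(A)$ when applied to $(A[\ve],I)$.

Everything is graded by the weight $w$, and the relative part is $w\ge1$. We have $\Z[\ve]=\Z\otimes^L_{\Z[t]}\Z$. The derived de Rham complex of $\Z$ over $\Z[t]$ is, weight by weight, the divided power algebra on $t$ with its divided power filtration \cite[VIII.2.2]{Il}. Hence $L\Omega_{\Z[\ve]}$ is the cone of multiplication by $t$ on this algebra, and
\begin{equation}\label{dR}
(L\Omega_{\Z[\ve]})_w=[\,\Z\xrightarrow{\ w\ }\Z\,].
\end{equation}
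The two terms have cohomological degrees $-1,0$ and Hodge degrees $w-1,w$.

\begin{prop}\label{char0}
$H^j(M^p(A))_\Q$ is $\Omega^j_{A\otimes\Q}$ for $0\le j<p$, and is zero otherwise. If $\Q\subset A$, then $M^p(A)=M^p(A)_\Q$.
\end{prop}

\begin{proof}
By \eqref{dR} and the K\"unneth formula, the weight $w$ part of $M^p(A)_\Q$ is the fibre of
$$w:\Omega_{A\otimes\Q}^{\le p-w}\to\Omega_{A\otimes\Q}^{<p-w}.$$
This fibre is $\Omega^{p-w}_{A\otimes\Q}$, placed in degree $p-w$. If $\Q\subset A$, all the $\ell$-adic completions in \eqref{rel} vanish.
\end{proof}

Fix a prime $\ell$. Let $\sN^i$, $i\ge0$, be the Nygaard filtration on the Nygaard-completed absolute prismatic cohomology of $A[\ve]$, with Breuil--Kisin twist $\{p\}$. Let $\gr^i=\sN^i/\sN^{i+1}$. The syntomic complex is the fibre of $\can-\varphi:\sN^p\to\sN^0$ \cite{BMS}, \cite[\S7.4]{BL}. The grading passes to these complexes; $\can$ preserves weights and $\varphi$ multiplies them by $\ell$ (\cite[\S3]{BM}, \cite[\S10]{AKN}). In the two cases below, $\gr^i$ is built from the $L\Omega^b$ with $b\le i$, and so has weights $\le i+1$. Hence $\sN^i$ is the product of its weight components, and
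\begin{equation}\label{syn}
M^p(A)^\wedge_\ell\simeq\operatorname{fib}\Big(\prod_{w\ge1}\sN^p_w\xrightarrow{\ \can-\varphi\ }\prod_{w\ge1}\sN^0_w\Big).
\end{equation}

\begin{prop}\label{charl}
If $k$ is a field of characteristic $\ell$, then
$$H^j(M^p(A))\cong\W_{p-j}\Omega_A^j.$$
The right hand side is zero unless $0\le j<p$.
\end{prop}

\begin{proof}
Both sides commute with filtered colimits, and the isomorphism we construct is natural. So we may take $A$ smooth over $\F_\ell$, and take de Rham complexes over $\F_\ell$. By \eqref{dR} and the K\"unneth formula,
\begin{equation}\label{conc}
\big(L\Omega^b_{A[\ve]}[-b]\big)_w\ \text{ is concentrated in degree }b-w.
\end{equation}

Before Nygaard completion, prismatic cohomology is here derived crystalline cohomology. We recall from \cite[\S8]{BMS} that $\sN^i/\ell\sN^{i-1}=L\Omega^{\ge i}$. Also, the divided Frobenius $\varphi_i:\sN^i\to\sN^0$ restricts to $\ell\varphi_{i+1}$ on $\sN^{i+1}$. It identifies $\gr^i$ with the $i$-th step $\mathrm{Fil}_i$ of the conjugate filtration of $L\Omega=\sN^0/\ell$, whose graded pieces are the $L\Omega^b[-b]$. The map $\varphi$ in \eqref{syn} is $\varphi_p$.

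In weight $w$, the complex $L\Omega^{\ge i}$ vanishes for $i>w+\dim A$. So the Nygaard filtration is eventually $\ell$-adic, and completion changes nothing. The K\"unneth formula and \eqref{dR} give $\sN^0_w=W\Omega^\bullet_A/w$. By \cite[III.1.4]{IR},
\begin{equation}\label{IR}
H^j(\sN^0_w)\cong W_{v_\ell(w)}\Omega_A^j.
\end{equation}

We claim that
\begin{align}
\can&:H^j(\sN^p_w)\to H^j(\sN^0_w)&&\text{is bijective for }w>p-j,\label{c1}\\
\varphi&:H^j(\sN^p_w)\to H^j(\sN^0_{\ell w})&&\text{is bijective for }w\le p-j.\label{c2}
\end{align}
The cone of $\can$ is built from the complexes \eqref{conc} with $b<p$. It lies in degrees $<p-w$, which proves \eqref{c1}. Let $C_i$ be the cone of $\varphi_i:\sN^i_w\to\sN^0_{\ell w}$. There are triangles
$$C_{i+1}\to C_i\to(L\Omega/\mathrm{Fil}_i)_{\ell w},$$
in which the first map is multiplication by $\ell$ on $\sN^0$. By Nygaard and $\ell$-adic completeness, $R\varprojlim C_i=0$. The third term is built from the complexes \eqref{conc} with $b>i$. Hence $C_p$ lies in degrees $>p-w$, which proves \eqref{c2}.

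The map \eqref{syn} is a product over the integers $w_0$ prime to $\ell$. Fix $w_0$ and $j$, and let $s$ be the number of $i\ge0$ with $\ell^iw_0\le p-j$. On $H^j$, the factor $w_0$ is the map
$$(x_i)_{i\ge0}\mapsto(\can\,x_i-\varphi\,x_{i-1})_{i\ge1},\qquad x_i\in H^j(\sN^p_{\ell^iw_0}).$$
There is no component $i=0$ in the target, because $\sN^0_{w_0}=0$. If $s=0$, this map is bijective by \eqref{c1}. If $s>0$, prescribe its value and $x_{s-1}$ arbitrarily. Then \eqref{c1} determines the $x_i$ with $i\ge s$, and \eqref{c2} determines those with $i<s-1$. So the map is surjective, and by \eqref{c2} and \eqref{IR} its kernel is $W_s\Omega^j_A$.

The product of these kernels over $w_0$ is the $\ell$-typical decomposition of $\W_{p-j}\Omega_A^j$ (see \cite{He}). This computes the completion of $M^p(A)$, and shows that its cohomology is killed by a power of $\ell$. By \eqref{rel}, $M^p(A)$ has $\ell$-primary torsion cohomology. The fibre of the completion map is thus both $\ell$-primary torsion and uniquely $\ell$-divisible, hence zero.
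\end{proof}

\begin{lem}\label{ampl}
$H^j(M^p(\Z))=0$ unless $0\le j\le2$, and it is torsion for $j\ne0$.
\end{lem}

\begin{proof}
Write $M=M^p(\Z)$. The second assertion is Proposition \ref{char0}. By \cite[Remark 5.5.8]{BL}, $\gr^i$ has a finite filtration whose pieces are $L\Omega^i[-i]$ and, for $b<i$, the fibres of multiplication by $i-b$ on $L\Omega^b[-b]$, all $\ell$-adically completed.

Filter \eqref{syn} by weight. Since $\varphi$ raises weights, the graded pieces are the fibres of $\can$. So $M_\ell^\wedge$ is a finite extension of the $\gr^i_w[-1]$ with $i<p$ and $1\le w\le p$. By \eqref{dR}, it is a finite extension of copies of $\Z_\ell$ in degrees $0,1$ and of finite groups in degrees $1,2$.

Thus $M/\ell$ lies in degrees $0,1,2$ for every $\ell$. It follows that $H^j(M)=0$ for $j<0$ and $j>3$, and that $H^3(M)$ is divisible. The Tate module $T_\ell H^3(M)$ is a torsion-free quotient of the finite group $H^2(M^\wedge_\ell)$, so it vanishes. Hence $H^3(M)=0$.
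\end{proof}

\section{The main theorem}

We need three more properties of $\Z(p)$.
\begin{itemize}
\item[(e)] On smooth $k$-schemes $\Z(p)[2p]\simeq E$ \cite{EM}, \cite{BK}. On their local rings $\Z(p)$ lies in degrees $\le p$ \cite[Corollary 4.4]{Ge}.
\item[(f)] On local rings, $\tau^{\le p}\Z(p)$ is the left Kan extension of motivic cohomology from smooth $\Z$-algebras, and $H^{p+1}(\Z(p))=0$ \cite[Corollaries 2.10, 2.12]{Bo2}.
\item[(g)] The $\Z(p)[2p]$ are Zariski sheaves which commute with filtered colimits of rings. They are the graded pieces of a natural filtration on $K$-theory. On a noetherian scheme of dimension $d$, its $p$-th step is $(p-d)$-connective \cite{Bo1}, \cite[Theorem G]{Bo2}.
\end{itemize}

\begin{lem}\label{lke}
For $A$ local, reduction modulo $I^2$ induces an equivalence $|E(R^h_\bullet,I)|\simeq M^p(A)[2p]$.
\end{lem}

\begin{proof}
Put $\bar R_\bullet=R_\bullet^h/I^2=A[\ve]/I^2$. By flatness, $I^2R^h_\bullet$ is the derived tensor product over $A[\ve]$ of $R^h_\bullet$ with the acyclic ideal $I^2$. So it is acyclic, and $R^h_\bullet\to\bar R_\bullet$ is a trivial Kan fibration. This means that $R_n^h$ surjects onto each relative matching ring. The kernels lie in $I$, so they are henselian ideals, and points of a smooth affine $\Z$-scheme $Y$ lift along these surjections. Hence $Y(R_\bullet^h)\to Y(\bar R_\bullet)$ is a trivial Kan fibration.

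A left Kan extension from smooth algebras is a colimit of functors $\Z[Y(-)]\otimes C$, with $C$ a complex. So (e) and (f) give
$$|E(R^h_\bullet)|\simeq|\tau^{\le p}\Z(p)(\bar R_\bullet)|[2p].$$
It remains to see that the direct summand $\Z(p)(\bar R_n,I)$ of $\Z(p)(\bar R_n)$ lies in degrees $\le p$. This holds rationally by \eqref{rel}, and modulo each $\ell$ by \eqref{rel} and \cite[Theorem 5.2]{AMMN}. So its cohomology vanishes in degrees $\ge p+2$. In degree $p+1$ it vanishes by (f).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For any $A$, the cycle class, \eqref{zar} and (e) give maps
$$\SZ^p(X,\bullet)\xrightarrow{\ c\ }|E(R_\bullet,I)|[-1]\longrightarrow M^p(A)[2p-1],$$
compatible with localization of $A$. If $A$ is local, we may take $k$ to be a field or a discrete valuation ring. Then the first map is an equivalence by Proposition \ref{move}, and the second by Proposition \ref{hensel} and Lemma \ref{lke}.

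In general, consider the cone of the composite as a presheaf on the principal open subsets of $X$. Its stalks vanish. By Proposition \ref{MV} and (g), it has the Mayer--Vietoris property for coverings by two principal open sets. It therefore satisfies Zariski descent \cite[\S\S2--3]{AHW}. Since $X$ is noetherian of finite dimension, it is zero.

For the spectral sequence, apply the filtration (g) to $K(\bar R_n,I)$ and realize in $n$. The graded pieces are the $M^p(A)[2p]$; the piece $p=0$ vanishes, since $\Z(0)$ does not see nilpotents. The connectivity bound is uniform in $n$ and gives convergence. Relative $K$-theory of a square-zero ideal can be computed degreewise \cite[I.2]{Go}, so the abutment is $K_*(A[\ve],I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{field}]
Take $j=2p-n-1$ in Propositions \ref{char0} and \ref{charl}. Then $p-j=n-p+1$, and $0\le j<p$ means $p\le n\le2p-1$.
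\end{proof}

\begin{proof}[Proof of Theorem \ref{integers}]
Write $M^p=M^p(\Z)$ and $K_i=K_i(\Z[\ve],I)$. The differentials of the spectral sequence go from $H^j(M^p)$ to $H^{j+2r+1}(M^{p+r})$ with $r\ge1$. They vanish by Lemma \ref{ampl}. We obtain $K_{2p-1}\cong H^1(M^p)$ and exact sequences
$$0\to H^2(M^{p+1})\to K_{2p}\to H^0(M^p)\to0.$$

By \cite[Theorems D and E]{LT}, the spectra $K(\Z[\ve],I)$ and $K(\Z[x,y]/(xy),(x,y))$ are both the loop spectrum of the reduced $K$-theory of the tensor algebra on $\Z[2]$. So by \cite{AG}, for $p\ge1$ the group $K_{2p}$ is infinite cyclic and $K_{2p-1}$ has order $((p-1)!)^2$.

The torsion group $H^2(M^{p+1})$ is therefore zero, and $H^0(M^p)\cong\Z$. Finally $H^2(M^1)=SH^1(\Z,-1)=0$. Theorem \ref{main} now gives the result.
\end{proof}

\begin{chal}
In \cite{BE1} the isomorphism on $0$-cycles is evaluation of an explicit differential form. The isomorphisms above are not explicit, and we have not compared them with that one. Is there a residue formula for the class in $\W_{n-p+1}\Omega_A^{2p-n-1}$ of a cycle of any dimension? Can one write down a subvariety of $Q^{2p-1}$, or a combination of subvarieties, which generates $SH^p(\Z,2p-1)$?
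\end{chal}

\end{document}
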